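\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.4cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{definition}{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathcal K}
\DeclareMathOperator{\Tr}{Tr}

\title{Lee--Yang zeros of antiferromagnetic Heisenberg chains and rings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that all Lee--Yang zeros of the spin-$\frac12$ antiferromagnetic Heisenberg chain lie
on the negative real axis of the fugacity plane. This holds for every length and temperature,
with open or periodic boundary conditions. It extends to inhomogeneous XXZ rings, to convex
repulsive interactions of unbounded range, and to repulsive spinless fermions in an arbitrary
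magnetic flux. The proof shows that the Trotter approximations, graded by particle number and
winding number, define Harnack curves. The absence of phase transitions in the magnetic field for
all summable convex repulsions follows as an application.
\end{abstract}

\section{Introduction}

\begin{definition}
Let $S_i^x,S_i^y,S_i^z$ be spin-$\frac12$ operators attached to the sites $i\in\Z/L\Z$, where
$L\ge2$. Put $n_i=S_i^z+\frac12$ and $\mathcal N=\sum_in_i$. The \emph{partition function} of a
Hermitian operator $H$ commuting with $\mathcal N$, at inverse temperature $\beta>0$, is
\[
 Z(z)=\Tr\big(z^{\mathcal N}e^{-\beta H}\big).
\]
It is a polynomial of degree $L$ with positive coefficients. Its zeros are the \emph{Lee--Yang
zeros} of $H$.
\end{definition}

The fugacity $z$ encodes a uniform magnetic field. The basic example is the XXZ ring
\begin{equation}\label{eq:xxz}
 H=\sum_{i=1}^L\Big(J_i\big(S^x_iS^x_{i+1}+S^y_iS^y_{i+1}\big)+K_iS^z_iS^z_{i+1}\Big).
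\end{equation}
It becomes an open chain when $J_L=K_L=0$, and the Heisenberg antiferromagnet when $J_i=K_i>0$.
For ferromagnets, the circle theorem of Lee and Yang~\cite{LY} has been known in the quantum case
since 1970--71.

\begin{theorem}[Asano \cite{Asano}, Suzuki and Fisher \cite{SF}]
If $K_i\le-|J_i|$ for all $i$, then all Lee--Yang zeros of~\eqref{eq:xxz} lie on the circle
$|z|=1$.
\end{theorem}

On the antiferromagnetic side, two solvable cases have all their zeros on the negative axis. One
is the Ising chain, by a result of Yang (see~\cite[Section~V]{Kim}). The other is the open XX
chain, which is a system of free fermions~\cite{LSM}. The Heisenberg chain lies between them.
The study of its zeros on finite chains goes back to Katsura~\cite{Katsura}, but to our knowledge
it has remained open whether they are real in the antiferromagnetic case.

Heilmann and Lieb~\cite{HL} proved reality of the zeros for a class of Ising antiferromagnets at
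sufficiently high temperature. For two coupled Ising chains such a restriction on the temperature
is already necessary, see Kam~\cite{Kam}. When the theorem of Suzuki and Fisher or its recent
fermionic version~\cite{RMZT} is applied to an antiferromagnet, it locates the zeros in a
\emph{staggered} field. Our main result settles the question for the uniform field.

An \emph{arc} is a set $I$ of consecutive sites of $\Z/L\Z$, possibly the whole ring. We write
$S_I^z=\sum_{i\in I}S_i^z$ and $n_I=\sum_{i\in I}n_i$.

\begin{theorem}\label{th:main}
Let $J_i,b_i\in\R$, and let $K_I\ge0$ for every arc $I$. Then for every $\beta>0$ all Lee--Yang
zeros of
\begin{equation}\label{eq:H}
 H=\sum_{i=1}^LJ_i\big(S^x_iS^x_{i+1}+S^y_iS^y_{i+1}\big)+\sum_IK_I(S_I^z)^2+\sum_{i=1}^Lb_iS_i^z
\end{equation}
are real and negative. In particular, this is true for~\eqref{eq:xxz} whenever all $K_i\ge0$, and
hence for Heisenberg antiferromagnets on open chains and on rings of even or odd length.
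\end{theorem}

Equivalently, the number of up spins in the Gibbs state is distributed as a sum of $L$ independent
Bernoulli variables.

\begin{remark}\label{rem:convex}
The Hamiltonian~\eqref{eq:xxz} is covered because $2S_i^zS_{i+1}^z=(S_i^z+S_{i+1}^z)^2-\frac12$.
More generally, let $v(d)$, $d\ge1$, be nonnegative, nonincreasing and convex, and let
$m=\lfloor L/2\rfloor$. Then $v(d)=v(m)+\sum_{r=2}^mc_r(r-d)_+$ for $d\le m$, with $c_r\ge0$.
Two sites at distance $d$ lie in exactly $(r-d)_+$ arcs of $r\le m$ sites. So the interaction
\begin{equation}\label{eq:long}
 \sum_{i<j}v(\operatorname{dist}(i,j))\,S_i^zS_j^z
\end{equation}
is also covered, up to an additive constant.

The sign condition cannot be dropped. For a single bond, $Z(z)$ is proportional to
$1+2e^{\beta K/2}\cosh(\beta J/2)z+z^2$. This has non-real zeros if $K<0$ and $\beta$ is small.
\end{remark}

For fermions the same proof allows complex hopping amplitudes, that is, a magnetic flux through
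the ring.

\begin{theorem}\label{th:fermi}
Let $c_i$, $i\in\Z/L\Z$, be fermionic annihilation operators, and let $n_i=c_i^\dagger c_i$. If
$t_i\in\C$, $b_i\in\R$ and $K_I\ge0$, then for every $\beta>0$ all Lee--Yang zeros of
\[
 H=-\sum_i\big(t_ic_i^\dagger c_{i+1}+\bar t_ic_{i+1}^\dagger c_i\big)+\sum_IK_In_I^2+\sum_ib_in_i
\]
are real and negative.
\end{theorem}

In the infinite-volume limit, the pressure takes the form it has for an ideal Fermi gas, with a
density of states that depends on the temperature.

\begin{theorem}\label{th:limit}
Let $v\ge0$ be convex and summable. Let $Z_L$ be the partition function of the ring with constant
$J_i=J$, zero fields $b_i$ and interaction~\eqref{eq:long}. For every $\beta>0$ there are a constant
$p_0$ and a probability measure $\mu$ on $[0,\infty)$ with finite mean such that
\[
 \lim_{L\to\infty}\frac1L\log Z_L(z)=p_0+\int\log(1+\rho z)\,d\mu(\rho),\qquad z>0.
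\]
In particular, the pressure extends holomorphically to $\C\setminus(-\infty,0]$.
\end{theorem}

For interactions of finite range, analyticity near the positive axis is due to Araki~\cite{Araki}.
Theorem~\ref{th:limit} includes $v(d)=d^{-s}$ for every $s>1$. For $1<s<2$ the sign of the
interaction matters, since Dyson's ferromagnet~\cite{Dyson} has a phase transition.

To prove these theorems, we expand the trace in world lines on a torus and record both the
particle number and the winding number. For the XX ring this gives the characteristic polynomial
of a dimer model, which defines a Harnack curve by a theorem of Kenyon, Okounkov and
Sheffield~\cite{KOS}. We show that repulsion preserves the Harnack property. Otherwise some model
would be extremal for its failure, and its curve would have a singular point after a Gaussian
deformation. We move the weights of that model along linear pencils that keep the singular point
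and remove configurations, as in the proof of Carath\'eodory's theorem. The process can only stop
at a dimer model or at independent variables, and for those no such singular point exists.

Throughout, a ``polynomial'' in two variables is a nonzero real Laurent polynomial
$P(\zeta)=\sum_{\nu\in\Z^2}c_\nu\zeta^\nu$, where $\zeta=(z,w)$. A \emph{singular point} of $P$ is a
point of $(\C\setminus\{0\})^2$ at which $P$ and its gradient vanish. We put
$\sigma(\nu)=(-1)^{\nu_1\nu_2}$.

\section{Harnack polynomials}

\begin{definition}
Let $\Delta$ be the Newton polygon of $P$. If $\dim\Delta\le1$, write
$P=\zeta^{\nu_0}p(\zeta^d)$, where $d\in\Z^2$ is primitive and $p$ is a polynomial in one variable
with $p(0)\ne0$. We call $P$ \emph{Harnack} if all zeros of $p$ are real, and
\emph{nondegenerate Harnack} if they are also simple.

If $\dim\Delta=2$, we call $P$ \emph{Harnack} if its real zero set is a possibly singular Harnack
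curve in the sense of~\cite[Definitions~2 and~3]{MR}. It is \emph{nondegenerate} if, in addition,
it has no singular points and its restrictions to the sides of $\Delta$ are nondegenerate.
\end{definition}

The \emph{amoeba} of $P$ is the image of its complex zero set under
$(z,w)\mapsto(\log|z|,\log|w|)$. The components of its complement are convex. The \emph{order} of
a component is the pair of winding numbers of $P$ along the two coordinate circles of the torus
over any of its points. Distinct components have distinct orders~\cite{FPT}.

We use Harnack curves only through the following known properties.

\begin{theorem}\label{th:known}
Let $\Delta$ be a two-dimensional lattice polygon, and consider polynomials with Newton polygon
$\Delta$.
\begin{enumerate}[\upshape(a)]
\item Every singular point of a Harnack polynomial is real, and the Hessian there is definite.
\item The nondegenerate Harnack polynomials form an open set. Its closure is the set of all
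Harnack polynomials.
\item If $P$ is nondegenerate Harnack, then all solutions of $P=\partial P/\partial z=0$ in
$(\C\setminus\{0\})^2$ are real. Moreover, every lattice point of $\Delta$ is the order of a
component of the complement of the amoeba.
\item Let $W_\nu>0$ for all $\nu\in\Delta\cap\Z^2$. Suppose that the lower convex hull of a function
$Q$ on $\Delta\cap\Z^2$ induces a unimodular triangulation. Then
$\sum\sigma(\nu)W_\nu e^{-\kappa Q(\nu)}\zeta^\nu$ is Harnack for all large $\kappa$.
\item Take a $\Z^2$-periodic planar bipartite graph with positive periodic edge weights. Let
$W_\nu$ be the total weight of the perfect matchings of its quotient that have height change
$\nu$. Then $\sum\sigma(\nu)W_\nu\zeta^\nu$ is Harnack.
\end{enumerate}
\end{theorem}

For (a) and (b) see Mikhalkin and Rullg\aa rd~\cite{MR}, Kenyon and
Okounkov~\cite{KO}, and Olarte~\cite[Theorem~1 and Section~2]{Olarte}. Items (c) and (d) are due to
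Mikhalkin~\cite[Lemmas~5--9 and the Appendix]{Mi}; the latter rests on Viro's patchworking. Item~(e)
is~\cite[Theorem~5.1]{KOS}. The height change is the flux of a matching, relative to a reference
matching, across two basic cycles of the torus. Other choices of the reference matching, the cycles
or the Kasteleyn signs only produce a monomial factor, a monomial change of variables, and sign
changes of $P$, $z$ and $w$. None of these affects the Harnack property.

\begin{lemma}\label{lem:var}
Let $P_\varepsilon$ be a smooth family of polynomials with a fixed Newton polygon $\Delta$. Let
$\zeta$ be a singular point of $P_0$, and let $\dot P$ be the derivative of the family at
$\varepsilon=0$.
\begin{enumerate}[\upshape(i)]
\item If $\dim\Delta=2$ and $P_\varepsilon$ is Harnack for small $\varepsilon\ge0$, then
$\dot P(\zeta)$ is zero or has the sign opposite to that of the Hessian of $P_0$ at $\zeta$.
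\item If $P_\varepsilon$ is Harnack for all small $|\varepsilon|$, then $\dot P(\zeta)=0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\dim\Delta=2$. By (a) the point $\zeta=(z_0,w_0)$ is real, and we may assume that the Hessian
is negative definite. Every $P$ close to $P_0$ has a unique local maximum near $\zeta$. Its value
$M(P)$ is continuous in $P$, and $M(P_\varepsilon)=\varepsilon\dot P(\zeta)+o(\varepsilon)$. So
both claims follow if $M(P)\ge0$ for all Harnack $P$ close to $P_0$.

By (b) we may take $P$ nondegenerate. Near $\zeta$, the equation $\partial P/\partial z=0$ defines a
holomorphic function $z(w)$, which is real for real $w$. For $P=P_0$ the function $P(z(w),w)$ has
a double zero at $w_0$. Hence it has two zeros near $w_0$ in general. They are real by (c), so
$M(P)\ge0$.

If $\Delta$ is a segment, then $\zeta$ corresponds to a real zero $t_0$ of multiplicity $k\ge2$ of
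a polynomial in one variable. If $\dot P(\zeta)\ne0$, this zero splits into the $k$ zeros
$t_0+(c\varepsilon)^{1/k}(1+o(1))$, with a real $c\neq0$. For a suitable sign of $\varepsilon$,
some of them are not real.
\end{proof}

For a positive definite quadratic form $Q$, put
\[
 P^{[\kappa]}(\zeta)=\sum_\nu c_\nu e^{-\kappa Q(\nu)}\zeta^\nu .
\]
Kornev~\cite{Kornev} has shown that such Gaussian deformations preserve the Harnack property. We
need the following strict form and include a proof.

\begin{lemma}\label{lem:gauss}
If $P$ is Harnack, then $P^{[\kappa]}$ is nondegenerate Harnack for every $\kappa>0$.
\end{lemma}

\begin{proof}
Let $\dim\Delta\le1$. Up to rescaling, $p=\sum a_jt^j$ is replaced by
$p_c=\sum a_je^{-cj^2}t^j$ with $c>0$. The polynomial $p_c$ has only real zeros by Laguerre's
theorem on multiplier sequences~\cite[Chapter~VIII]{Levin}. Suppose that for some $c>0$ it has a
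zero of multiplicity $k\ge2$. The polynomials $q_c=(t\,d/dt)^{k-2}p_c$ also have only real zeros.
At the point in question $q_c$ has an exactly double zero, so
$\partial_cq_c=-(t\,d/dt)^2q_c\ne0$ there. This contradicts Lemma~\ref{lem:var}(ii).

Let $\dim\Delta=2$. Suppose that $P^{[\kappa]}$ is Harnack for $0\le\kappa\le\kappa_1$, where
$\kappa_1>0$. At a singular point of $P^{[\kappa_1]}$, the derivative of
$P^{[\kappa_1-\varepsilon]}$ in $\varepsilon$ would be
$Q(z\partial_z,w\partial_w)P^{[\kappa_1]}$. This number is nonzero and has the sign of the
Hessian, contrary to Lemma~\ref{lem:var}(i). The restrictions to the sides are nondegenerate by
the first paragraph. Thus $P^{[\kappa_1]}$ is nondegenerate.

By (b), it follows that a nondegenerate Harnack polynomial stays so for all $\kappa\ge0$. By (b)
again, every Harnack polynomial stays Harnack. The preceding paragraph then gives nondegeneracy.
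\end{proof}

\begin{lemma}\label{lem:sym}
Let $P=\sum_{N=0}^L\sum_j(-1)^{Nj}W_{N,j}z^Nw^j$ be Harnack with a two-dimensional Newton polygon.
Suppose that $W_{N,j}=W_{N,-j}\ge0$ and $W_{N,0}>0$ for $0\le N\le L$. Then each of the following
polynomials in $z$ has only real zeros or vanishes identically:
\[
 Z_\tau(z)=\sum_{N,j}W_{N,j}\tau^jz^N\quad(\tau=\pm1),\qquad\qquad P(z,w)\quad(|w|=1).
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:gauss} with $Q=N^2+j^2$ and by Hurwitz's theorem, we may assume that $P$ is
nondegenerate. For $0\le N\le L$, the component of order $(N,0)$ exists by (c). It is convex, and
it is symmetric in the first coordinate axis because $P(z,1/w)=P(z,w)$. Hence it contains a point
$(\log s_N,0)$.

For $|w|=1$, the polynomial $P(\cdot,w)$ has real coefficients. It has no zeros on $|z|=s_N$ and
exactly $N$ zeros in $|z|<s_N$. So $s_0<s_1<\dots<s_L$, and each of the $L$ annuli between these
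circles contains exactly one zero. These zeros must be real.

Fix $N$. The function $z^{-N}P$ has a continuous argument on the torus $|z|=s_N$, $|w|=1$. The sum
of the values of this argument at two conjugate points is a multiple of $2\pi$, hence constant.
Therefore $z^{-N}P$ has the same sign at the four real points of the torus.

Let $a$ and $b$ be the sums of $W_{k,j}s_N^{k}$ over $k\equiv N\pmod2$, with $j$ even and odd
respectively. Let $c$ and $d$ be the corresponding sums over $k\not\equiv N$. Up to a positive
factor, the four values of $z^{-N}P$ are
\[
 a+\epsilon b+\epsilon'c-\epsilon\epsilon'd,\qquad \epsilon,\epsilon'=\pm1 .
\]
Their mean $a$ is positive, so all of them are positive. In particular $a>b+c+d$, and
\[
 (-1)^NZ_\tau(-s_N)=a+\tau b-c-\tau d>0 .
\]
Thus $Z_\tau$, whose degree is at most $L$, changes sign $L$ times on the negative axis.
\end{proof}

\section{Height functions and singular points}

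Let $\Gamma$ be a connected directed graph on a vertex set $V$. Assume that $\Z^2$ acts freely on
$\Gamma$, with finitely many orbits of vertices and edges. Assume also that $\Gamma$ contains, as an
invariant subgraph, the graph of a $\Z^2$-periodic triangulation $\mathcal T$ of the plane. The
graph $\Gamma$ itself need not be planar.

\begin{definition}
A \emph{height function} is a map $h\colon V\to\Z$, taken up to an additive constant, such that
$h(v)-h(u)\in\{0,1\}$ for every edge $u\to v$, and
\[
 h(v+a)=h(v)+\langle a,\nu(h)\rangle\qquad(v\in V,\ a\in\Z^2)
\]
for some $\nu(h)\in\Z^2$, called the \emph{slope} of $h$.
\end{definition}

The set $\Omega$ of height functions is finite. Put $D_{uv}(h)=h(u)-h(v)$. A function on $\Omega$
is \emph{affine} if it is a real linear combination of $1$ and the $D_{uv}$. For example, the
coordinates of $\nu$ are affine. For a nonzero weight $\omega\colon\Omega\to[0,\infty)$, put
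\[
 W_\omega(\nu)=\sum_{\nu(h)=\nu}\omega(h),\qquad
 P_\omega(\zeta)=\sum_\nu\sigma(\nu)W_\omega(\nu)\zeta^\nu .
\]
The aim of this section is the following statement.

\begin{theorem}\label{th:height}
Let $\omega=\exp\big(\ell-\sum_k\gamma_kD_{u_kv_k}^2\big)$, where $\ell$ is affine, the sum is
finite and $\gamma_k\ge0$. Then $P_\omega$ is Harnack.
\end{theorem}

We first introduce a compact class of weights. Let $\emptyset\ne E\subset\Omega$. Call two
vertices $u,v$ \emph{close on $E$} if $\max_ED_{uv}-\min_ED_{uv}\le1$. The ends of an edge of
$\Gamma$ are always close. Define
\[
 \widehat E=\{h\in\Omega:\ D_{uv}(h)\in D_{uv}(E)\text{ whenever $u,v$ are close on $E$}\}.
\]
A \emph{coupling for $E$} is a function $XY$ on $\widehat E$, where $X=D_{ux}-c$ and $Y=D_{vx}-c'$
take values in $\{0,1\}$ on $E$, and hence on $\widehat E$. Here $u,v,x$ are vertices and $c,c'$ are
integers. There are finitely many such functions. If $E\subset E'$, then
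$\widehat E\subset\widehat{E'}$, and couplings for $E'$ restrict to couplings for $E$.

From now on, weights are normalized to have total mass one, and normalizing factors are omitted.

\begin{definition}
A weight $\omega$ with support $E$ is \emph{admissible} if it is a limit of weights
\begin{equation}\label{eq:adm}
 \omega_n=\mathbf 1_{\widehat E}\,\exp\Big(\ell_n+\sum_{i=1}^m\gamma_{i,n}C_i\Big),
\end{equation}
where the $\ell_n$ are affine, $\gamma_{i,n}\ge0$, and $C_1,\dots,C_m$ are couplings for $E$. The
least possible $m$ is denoted by $m(\omega)$.
\end{definition}

\begin{lemma}\label{lem:adm}
\begin{enumerate}[\upshape(i)]
\item The admissible weights form a compact set. It contains $e^\ell$ for every affine $\ell$.
\item Let $\omega$ be admissible with support $E$. If $g$ is an affine function plus a nonnegative
combination of couplings for $E$, then $\omega e^g$ is admissible.
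\item Let $\omega$ be admissible, and let a lattice point $\nu=\sum\lambda_i\nu^{(i)}$ be a convex
combination of lattice points. Then
$W_\omega(\nu)\ge|\Omega|^{-1}\prod_iW_\omega(\nu^{(i)})^{\lambda_i}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) In a convergent sequence of admissible weights we may assume that the support $E'$ is
constant. The limit has support $E\subset E'$ and is a limit of weights~\eqref{eq:adm} built on
$\widehat{E'}$. Restricting these weights to $\widehat E$ does not change the limit. The second
claim of (i) is immediate from the definition, and so is (ii).

(iii) It suffices to treat a weight $\omega$ of the form~\eqref{eq:adm} with all
$W_\omega(\nu^{(i)})>0$. Choose $h_i$ of slope $\nu^{(i)}$ with
$\omega(h_i)\ge W_\omega(\nu^{(i)})/|\Omega|$. We use the standard rounding
\[
 h=\Big\lfloor\theta+\sum_i\lambda_ih_i\Big\rfloor,\qquad\theta\text{ uniform on }[0,1).
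\]
Each $D_{uv}(h)$ is the floor or the ceiling of $\sum\lambda_iD_{uv}(h_i)$, and has this number as
its mean. Hence $h\in\widehat E$ and $\nu(h)=\nu$. For affine $\ell$, the mean of $\ell(h)$ is
$\sum\lambda_i\ell(h_i)$.

A coupling can be written as $C=X-(X-Y)_+$, where $X-Y$ is $D_{uv}$ plus an integer. The function
$t\mapsto t_+$ is convex, and it is affine between consecutive integers. So the mean of $C(h)$ is
at least $\sum\lambda_iC(h_i)$. Therefore $\log\omega(h)\ge\sum\lambda_i\log\omega(h_i)$ for some
$\theta$.
\end{proof}

For the rest of this section, fix
\[
 Q(\nu)=\nu_1^2+\sqrt2\,\nu_1\nu_2+\sqrt3\,\nu_2^2 .
\]
This form induces a unimodular triangulation of every lattice polygon. Indeed, all lattice points
are vertices of the induced subdivision, since $Q$ is strictly convex. Four vertices of one cell
would satisfy a rational affine relation that annihilates $Q$. As $1,\sqrt2,\sqrt3$ are linearly
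independent over $\mathbb Q$, this relation would annihilate all quadratic polynomials, which is
impossible.

The number $\kappa_*$ in the next lemma is an analogue of the de Bruijn--Newman constant.

\begin{lemma}\label{lem:kappa}
Let $\Lambda$ be the set of all $\kappa\ge0$ such that $P_\omega^{[\kappa]}$ has a real singular
point for some admissible $\omega$. Then $\Lambda$ is compact. If
$\kappa_*=\max(\Lambda\cup\{0\})$, then $P_\omega^{[\kappa]}$ is Harnack for all admissible
$\omega$ and all $\kappa\ge\kappa_*$.
\end{lemma}

\begin{proof}
Multiplying $\omega$ by the exponential of a linear function of $\nu$ rescales $z$ and $w$. So the
singular point can always be moved to $\{\pm1\}^2$, and $\Lambda$ is closed by
Lemma~\ref{lem:adm}(i).

Suppose that $P_{\omega_n}^{[\kappa_n]}$ is singular at $\zeta\in\{\pm1\}^2$ and
$\kappa_n\to\infty$. Normalize the numbers $W_{\omega_n}(\nu)e^{-\kappa_nQ(\nu)}$ to have maximum
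one, and pass to a limit $c(\nu)$ with support $F$. By Lemma~\ref{lem:adm}(iii) and the strict
convexity of $Q$, no lattice point is a nontrivial convex combination of points of $F$: its
normalized coefficient would tend to infinity. In particular, the points of $F$ are distinct
modulo $2$.

The sign $\sigma(\nu)\zeta^\nu$ takes one value on one class modulo $2$ and the opposite value on
the other three. Hence the limiting equations
\[
 \sum_{\nu\in F}\sigma(\nu)\zeta^\nu c(\nu)=0,\qquad
 \sum_{\nu\in F}\sigma(\nu)\zeta^\nu c(\nu)\,\nu=0
\]
express one point of $F$ as a convex combination of the others. This contradiction shows that
$\Lambda$ is bounded.

Now fix an admissible $\omega$, and let $\Delta$ be the Newton polygon of $P_\omega$. By
Lemma~\ref{lem:adm}(iii), $W_\omega>0$ on $\Delta\cap\Z^2$. Suppose that $\dim\Delta\le1$. For
large $\kappa$, the zeros of the corresponding polynomial in one variable have distinct moduli by
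Rouch\'e's theorem, so they are real. As $\kappa$ decreases, they cannot collide while
$\kappa>\kappa_*$. This proves the claim in this case, with nondegeneracy for $\kappa>\kappa_*$.

Suppose that $\dim\Delta=2$. The restriction of $\omega$ to the slopes on a side of $\Delta$ is a
limit of weights $\omega e^{\langle y,\nu\rangle}$, so it is admissible. Thus, for
$\kappa>\kappa_*$, the restrictions of $P_\omega^{[\kappa]}$ to the sides are nondegenerate. If
$P_\omega^{[\kappa]}$ is Harnack for such a $\kappa$, it is therefore nondegenerate, by (a). By (b),
the set of $\kappa>\kappa_*$ for which it is Harnack is open and closed in $(\kappa_*,\infty)$. By
(d), this set is not empty. The value $\kappa=\kappa_*$ is covered by (b).
\end{proof}

We shall prove that $\kappa_*=0$. \emph{In the next three lemmas, assume that $\kappa_*>0$.} Fix
$\zeta\in\{\pm1\}^2$ which is a singular point of $P_\omega^{[\kappa_*]}$ for some admissible
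$\omega$, and call all such weights \emph{critical}. Choose a critical $\omega$ whose support $E$
has the least size and, subject to this, with the least $m(\omega)$.

For a function $g$ on $E$, put
\[
 \varphi(g)=\sum_{h\in E}g(h)\,\omega(h)\,\sigma(\nu(h))\,\zeta^{\nu(h)}e^{-\kappa_*Q(\nu(h))},
 \qquad \psi(g)=\varphi(g\nu)\in\R^2 .
\]
An admissible weight $\omega g$ is critical exactly when $\varphi(g)=0$ and $\psi(g)=0$. In
particular, $\psi(1)=0$. Lemmas~\ref{lem:var}(ii) and~\ref{lem:kappa}, applied to the weights
$\omega e^{\varepsilon\ell}$, give
\begin{equation}\label{eq:stat}
 \varphi(\ell)=0\quad\text{for every affine }\ell .
\end{equation}

\begin{lemma}\label{lem:m}
We have $m(\omega)=0$.
\end{lemma}

\begin{proof}
Suppose not, and take a sequence~\eqref{eq:adm} with $m=m(\omega)$. Write $C_1=XY$, where
$X=D_{ux}-c$ and $Y=D_{vx}-c'$. We may assume that $\gamma_{1,n}\to\gamma\in[0,\infty]$. Then
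$\gamma>0$, since otherwise $C_1$ could be omitted.

We claim that all four values of $(X,Y)$ occur on $E$. If $(0,1)$ or $(1,0)$ does not occur, then
$u,v$ are close on $E$. In that case $XY$ equals $Y$ or $X$ on $\widehat E$ and can be absorbed into
$\ell_n$. If $(1,1)$ does not occur, multiply $\omega_n$ by $\exp(-\gamma_{1,n}XY)$. If $(0,0)$
does not occur, multiply it by $\exp(-\gamma_{1,n}(1-X)(1-Y))$. The factor equals $1$ on $E$ and is
at most $1$ on $\widehat E$, so it removes $C_1$ without changing the limit. Each case contradicts
the minimality of $m$.

A positive function $p$ on $\{0,1\}^2$ satisfies $p(X,Y)=\exp(\ell+r(p)XY)$, where $\ell$ is affine
and
\[
 r(p)=\log\frac{p(0,0)\,p(1,1)}{p(0,1)\,p(1,0)} .
\]
So $\omega\,p(X,Y)$ is admissible if $r(p)\ge-\gamma$, and it needs fewer couplings than $\omega$
if $r(p)=-\gamma$. In particular, $\omega e^{\varepsilon XY}$ is admissible for small
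$|\varepsilon|$, and $\varphi(XY)=0$ by Lemma~\ref{lem:var}(ii). Together with~\eqref{eq:stat},
this shows that $\varphi$ vanishes on the four-dimensional space of functions of $(X,Y)$.

The kernel of $\psi$ on this space has dimension at least two and contains the constants. Choose
$g$ in the kernel with minimum $0$ and maximum $1$. Consider the pencil $p_\lambda=1-\lambda g$ for
$0\le\lambda<1$, and note that $r(p_0)=0>-\gamma$. If $r(p_\lambda)=-\gamma$ for some $\lambda$,
then $\omega p_\lambda$ is critical, has support $E$ and needs fewer couplings. Otherwise all
$\omega p_\lambda$ are critical. Then so is their limit $\omega(1-g)$, which has a smaller support.
Both cases contradict the choice of $\omega$.
\end{proof}

Write $u\sim v$ if $D_{uv}$ is constant on $E$. Let $\K$ be the simplicial complex whose vertices
are the classes of $\sim$, and whose simplices are the sets of classes that are pairwise close on
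$E$. It is connected because $\Gamma$ is, and $\Z^2$ acts on it. We denote classes by their
representatives.

Fix $o\in V$ and put $\Phi(u)=\psi(D_{uo})$. Since $\psi(1)=0$, this depends only on the class of
$u$. Extend $\Phi$ linearly over simplices to a map $\K\to\R^2$. Then
\begin{equation}\label{eq:equiv}
 \Phi(u+a)=\Phi(u)+Ba\qquad(a\in\Z^2),
\end{equation}
where $B=\varphi(\nu\nu^{\mathsf T})$ is the Hessian of $P_\omega^{[\kappa_*]}$ at $\zeta$ in
logarithmic coordinates. For dimer models, maps of a similar kind appear as the circle pattern
embeddings of~\cite{KLRR}.

\begin{lemma}\label{lem:star}
The complex $\K$ is locally finite, and $\Phi$ is injective on the closed star of each vertex.
\end{lemma}

\begin{proof}
Fix a vertex $x$. For each neighbour $u$ of $x$ in $\K$, the function
$X_u=D_{ux}-\min_ED_{ux}$ maps $E$ onto $\{0,1\}$. It determines the class of $u$, so $\K$ is
locally finite. Two neighbours $u,u'$ are close exactly when $X_u\le X_{u'}$ or $X_{u'}\le X_u$
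on $E$.

A point of the closed star has positive barycentric coordinates $\alpha_1,\dots,\alpha_p$ at
certain neighbours of $x$, where $p\ge0$. The functions attached to these neighbours form a chain
$X_1\ge\dots\ge X_p$. Put $A=\sum\alpha_kX_k$. Then $\min_EA=0$, and $\Phi$ maps the point to
$\Phi(x)+\psi(A)$. The function $A$ determines the point, because the $X_k$ are the indicators of
the nonempty sets $\{A>t\}$, $t\ge0$.

Suppose that two distinct points have the same image. Let $A=\sum\alpha_kX_k$ and
$A'=\sum\alpha'_lY_l$ be their functions. Then $\psi(A-A')=0$. Moreover, $A-A'$ is not constant on
$E$, since $A\ne A'$ and both have minimum zero. Put $M=\max_E(A-A')$.

For $\varepsilon>0$, choose a concave function $\chi$ on $\R$ with
$\chi(t)=\log(M+\varepsilon-t)$ for $t\le M$. Put
$f(k,l)=\chi(\alpha_1+\dots+\alpha_k-\alpha'_1-\dots-\alpha'_l)$. Since the $X_k$ form a chain, and
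so do the $Y_l$, telescoping gives
\[
 \chi(A-A')=\ell+\sum_{k,l\ge1}\big(f(k,l)-f(k-1,l)-f(k,l-1)+f(k-1,l-1)\big)X_kY_l
\]
on $E$, with an affine $\ell$. The coefficients in the sum are nonnegative because $\chi$ is
concave. By Lemma~\ref{lem:adm}, the weight $\omega\,(M+\varepsilon-A+A')$ is admissible, and so is
its limit $\omega\,(M-A+A')$. The limit is critical by~\eqref{eq:stat} and because
$\psi(A-A')=0$. Its support is smaller than $E$, a contradiction.
\end{proof}

\begin{lemma}\label{lem:free}
The polynomial $P_\omega$ is Harnack.
\end{lemma}

\begin{proof}
For an oriented edge $uv$ of $\K$ and $h\in\widehat E$, let $\xi_{uv}(h)\in\{\pm\frac12\}$ be
$D_{vu}(h)$ minus the midpoint of its two values on $E$. This does not depend on the
representatives. It is antisymmetric and $\Z^2$-invariant. The sum of $\xi(h)$ around an oriented
triangle of $\K$ does not depend on $h$.

Suppose that $\K$ is simply connected. We claim that \emph{every} invariant antisymmetric function
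$\xi$ with values $\pm\frac12$ and with these sums around triangles comes from a unique
$h\in\widehat E$. Indeed, fix $h_0\in E$. Then $\xi-\xi(h_0)$ is an invariant integer cocycle, so
it is the differential of an integer function $f$ on the classes. The difference $f(v+a)-f(v)$
is independent of $v$ and additive in $a$. On each close pair, and in particular on each edge of
$\Gamma$, the increment of $h=h_0+f$ is one that occurs on $E$. So $h\in\widehat E$, and uniqueness
follows from connectedness. Under this bijection, the affine functions on $\widehat E$ are the
affine functions of the coordinates of $\xi$.

Let $\Delta$ be the Newton polygon of $P_\omega$. It is not a point, since a monomial has no zeros.

\smallskip
\emph{Case 1: $\Delta$ is a segment}, with primitive direction $d$. By~\eqref{eq:stat}, $\Phi$ takes
values in the line $\R d$. By Lemma~\ref{lem:star}, $\K$ has no triangles, and each vertex has at
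most one neighbour on each side. Thus $\K$ is a path and $\Phi$ is injective.

We have $v+a\sim v$ exactly when $\langle a,d\rangle=0$. By~\eqref{eq:equiv}, a vector $a$ with
$\langle a,d\rangle=1$ therefore shifts the path by some number $r\ge1$ of edges. So
$\widehat E=\{\pm\frac12\}^r$, and $\nu(h)=\nu^{(0)}+kd$, where $k$ is the number of positive
coordinates. By Lemma~\ref{lem:m}, $\omega$ is a limit of product measures, hence a product measure.
Also, $\sigma(\nu^{(0)}+kd)$ has the form $\pm(\pm1)^k$. Therefore $P_\omega$ is a monomial times a
product of real linear factors in $\zeta^d$.

\smallskip
\emph{Case 2: $\dim\Delta=2$.} The matrix $B$ is invertible by Lemma~\ref{lem:kappa} and (a). Since
$\K$ has finitely many orbits of simplices, $\Phi$ is proper by~\eqref{eq:equiv}. By
Lemma~\ref{lem:star}, $\K$ has no three-dimensional simplices, and the image of each edge has at
most one of its triangles on each side.

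We show that $\Phi$ is a homeomorphism. Sending vertices to their classes defines a simplicial map
$\mathcal T\to\K$. Its composition with $\Phi$ is a map of the plane at bounded distance from the
linear map $B$, so it has degree $\pm1$. Let $\mathcal Y$ be the set of triangles of $\K$ that are
images of an odd number of triangles of $\mathcal T$. This set is not empty, since a generic point
of the plane has an odd number of preimages. The image of a cycle modulo $2$ is a cycle, so each
edge of $\K$ lies in an even number of triangles of $\mathcal Y$.

Hence each edge of a triangle of $\mathcal Y$ lies in exactly two such triangles, which are mapped
to opposite sides of it. If $x$ is a vertex of a triangle of $\mathcal Y$, then the images of the
triangles of $\mathcal Y$ at $x$ therefore cover a neighbourhood of $\Phi(x)$. By
Lemma~\ref{lem:star}, every simplex containing $x$ is a face of one of these triangles. As $\K$ is
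connected, it consists of $\mathcal Y$ and its faces. So $\Phi$ is a proper local homeomorphism. It
is thus a covering of the plane, and hence a homeomorphism.

Now $\K$ is a periodic triangulation of the plane. The counterclockwise sum of $\xi$ around a
triangle is not $\pm\frac32$, because each $\xi_{uv}$ takes both values. Call the triangle white if
the sum is $\frac12$, and black if it is $-\frac12$.

Adjacent triangles have different colours. Suppose, for example, that the counterclockwise
triangles $xyu$ and $yxv$ are both white. If $\xi_{xy}=-\frac12$, then $\xi_{xu}=-\frac12$. If
$\xi_{xy}=\frac12$, then $\xi_{xv}=\frac12$. In both cases $\xi_{xu}\le\xi_{xv}$. So $u,v$ are
close, and $xyuv$ is a three-dimensional simplex, which is impossible. Two black triangles are
treated in the same way.

Thus the dual graph $G$ of $\K$ is planar, periodic and bipartite. Orient each edge of $\K$ with
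its white triangle on the left. The conditions on the sums say that each triangle has exactly one
edge with $\xi=-\frac12$. So $\widehat E$ is the set of perfect matchings of $G/\Z^2$. Summing
$\xi$ along a path from $v$ to $v+a$ shows that $\nu(h)$ is the height change of the matching, up
to a constant and the choice of orientations.

It remains to see that $\omega$ is given by positive edge weights. By Lemma~\ref{lem:m},
$\omega=\lim e^{\ell_n}$ on $\widehat E$. Extend $\ell_n$ affinely to the polytope of fractional
perfect matchings. This polytope is the convex hull of $\widehat E$, because the graph is bipartite.
So $\ell_n\le0$ on it. Let $\bar h$ be the mean of $\omega$ in this polytope. The numbers
$\ell_n(\bar h)$ are bounded, and $\bar h$ is positive on every edge. For any matching $h$ and
small $\delta>0$, the point $(1+\delta)\bar h-\delta h$ lies in the polytope, whence
$\delta\ell_n(h)\ge(1+\delta)\ell_n(\bar h)$. Therefore $\omega>0$ on $\widehat E$, and
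$\log\omega$ is affine. Now (e) shows that $P_\omega$ is Harnack.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:height}]
If $\kappa_*>0$, then $P_\omega^{[\kappa_*]}$ has no singular points for the critical weight chosen
above, by Lemmas~\ref{lem:free} and~\ref{lem:gauss}. This is a contradiction, so $\kappa_*=0$. By
Lemma~\ref{lem:kappa}, the theorem holds for the weights $e^\ell$, on every graph $\Gamma$
satisfying our assumptions.

To include a factor $q^{D_{uv}^2}$ with $0<q<1$, add to $\Gamma$ a path of $2m$ edges from $v$ to
$u$ with new interior vertices, together with all its translates. Direct $m$ edges along the path
and $m$ against it. Let $x_1,\dots,x_m$ and $y_1,\dots,y_m$ be their increments, so that
$D_{uv}=\sum x_k-\sum y_k$. Multiply the weight by $\prod_kq^{(2k-1)(x_k+y_k)}$, which is the
exponential of an affine function. Summation over the new heights produces the coefficient of
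$t^{D_{uv}}$ in
\[
 \prod_{k=1}^m(1+q^{2k-1}t)(1+q^{2k-1}t^{-1}).
\]
By Jacobi's triple product identity, this coefficient tends to
$q^{D_{uv}^2}\prod_{k\ge1}(1-q^{2k})^{-1}$ as $m\to\infty$. Do this for every quadratic term. For
large $m$ the Newton polygon is that of $P_\omega$. For a fixed Newton polygon, the Harnack property
passes to limits.
\end{proof}

\section{Proofs of Theorems~\ref{th:main}, \ref{th:fermi} and~\ref{th:limit}}

Work in the basis in which all $n_i$ are diagonal, and regard up spins as particles. The matrix
$a_i^+=S_i^+S_{i+1}^-$ moves a particle from $i+1$ to $i$, and its transpose $a_i^-$ moves it back.
For $t_i>0$ and $w\neq0$, put
\[
 H(w)=U-\sum_{i=1}^Lt_i\big(w_ia_i^++w_i^{-1}a_i^-\big),\qquad
 U=\sum_IK_In_I^2+\sum_ib_in_i,
\]
where $w_L=w$ and $w_i=1$ for $i<L$. For an integer $M\ge L$, let $\varepsilon=\beta/(2M)$ and
\[
 A(w)=e^{-\varepsilon U}\prod_{i=1}^L\big(1+\varepsilon t_iw_ia_i^+\big)
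       \prod_{i=1}^L\big(1+\varepsilon t_iw_i^{-1}a_i^-\big),\qquad
 \Theta_M(w)=\big(A(w)A(1/w)^{\mathsf T}\big)^M .
\]
Since $A(w)A(1/w)^{\mathsf T}=1-2\varepsilon H(w)+O(\varepsilon^2)$, we have
$\Theta_M(w)\to e^{-\beta H(w)}$ as $M\to\infty$. Write
\begin{equation}\label{eq:W}
 \Tr\big(z^{\mathcal N}\Theta_M(w)\big)=\sum_{N=0}^L\sum_jW_{N,j}z^Nw^j .
\end{equation}

\begin{lemma}\label{lem:trotter}
The numbers $W_{N,j}$ in~\eqref{eq:W} satisfy the hypotheses of Lemma~\ref{lem:sym}.
\end{lemma}

\begin{proof}
The identity $\Theta_M(w)^{\mathsf T}=\Theta_M(1/w)$ gives $W_{N,j}=W_{N,-j}$. Expanding the trace
gives a sum, with positive weights, over periodic histories of the particles. The particles may
stay at rest, so $W_{N,0}>0$. One particle may go round the ring, so $W_{1,1}>0$. Hence the Newton
polygon is two-dimensional.

Repeat the factors of $\Theta_M$ periodically in time, and unroll the ring to $\Z$. Attach a height
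$\eta_i$ to the bond $(i,i+1)$, so that $\eta_i-\eta_{i-1}=n_i$. Then $a_i^\pm$ changes $\eta_i$ by
$\pm1$. Let $V=\Z^2$, where the vertex $(i,k)$ carries the value of $\eta_i$ between the $k$th and
the $(k+1)$st hopping factor on the bond $i\bmod L$. At each moment, one vertex of each column is
current.

Join two vertices of adjacent columns if they are ever current together, and direct the edge
towards the larger $i$. Join consecutive vertices of each column as well. Direct such an edge
forward in time if the factor between them contains $a_i^+$, and backward if it contains $a_i^-$.
Each hopping factor adds one triangle on each side of its column. So we obtain a triangulation of
the plane, invariant under translation by $(L,0)$ and $(0,4M)$.

The height functions on this graph are exactly the periodic histories. The slope of a history is
$(N,j)$, where $N$ is the number of particles and $j$ is the exponent of $w$. A hopping factor
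contributes $\varepsilon t_i$ raised to the increment along the corresponding edge. In each factor
$e^{-\varepsilon U}$, the numbers $n_i$ and $n_I$ are differences of heights at current vertices.
So the weight has the form required in Theorem~\ref{th:height}, and
$\sum(-1)^{Nj}W_{N,j}z^Nw^j$ is Harnack.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By continuity we may assume that all $J_i\ne0$. We have
$S^x_iS^x_{i+1}+S^y_iS^y_{i+1}=\frac12(a_i^++a_i^-)$, and $(S_I^z)^2-n_I^2$ is an affine function of
the $n_i$. Conjugation by $(-1)^{n_i}$ changes the signs of $J_{i-1}$ and $J_i$ and preserves $Z$.
So we may assume that $J_i<0$ for $i<L$.

Up to an additive constant and a change of the $b_i$, the Hamiltonian~\eqref{eq:H} is now $H(\tau)$,
with $t_i=|J_i|/2$ and $\tau=\pm1$. By Lemmas~\ref{lem:trotter} and~\ref{lem:sym}, each polynomial
$\Tr(z^{\mathcal N}\Theta_M(\tau))$ has only real zeros or vanishes identically. By Hurwitz's
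theorem, the limit $Z$ has only real zeros. They are negative because its coefficients are positive.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:fermi}]
We may assume that all $t_i\ne0$. Multiplying the $c_i$ by phases, we make $t_i$ positive for $i<L$
and leave a phase $e^{\mathrm i\phi}$ on the last bond. The Jordan--Wigner
transformation~\cite{LSM} identifies the Hamiltonian on the $N$-particle space with the restriction
of $H\big((-1)^{N-1}e^{\mathrm i\phi}\big)$, with hopping amplitudes $|t_i|$. Hence
\[
 Z(z)=\lim_{M\to\infty}\sum_{N,j}(-1)^{Nj}W_{N,j}\,z^N\big(-e^{\mathrm i\phi}\big)^j .
\]
These are the polynomials $P(z,w)$ of Lemma~\ref{lem:sym}, with $|w|=1$. We conclude as before.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:limit}]
A nonnegative, convex and summable sequence is nonincreasing. By Theorem~\ref{th:main} and
Remark~\ref{rem:convex},
\[
 Z_L(z)=Z_L(0)\prod_{k=1}^L(1+\rho_kz),\qquad\rho_k>0 .
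\]
Let $\mu_L$ be the empirical measure of the $\rho_k$. Each one-particle energy differs from the
energy of the empty state by at most $c=|J|+\sum_dv(d)$. Therefore
\[
 \int\rho\,d\mu_L=\frac{Z_L'(0)}{L\,Z_L(0)}\le e^{\beta c}.
\]
So a subsequence of $(\mu_L)$ converges weakly to a probability measure $\mu$ with finite mean. The
same bound makes $\log(1+\rho z)$ uniformly integrable for each $z>0$. Also,
$L^{-1}\log Z_L(0)\to p_0=-\frac\beta4\sum_dv(d)$.

This proves the formula along the subsequence. The full limit exists because the interaction is
summable~\cite{Israel}. Finally, the integral is holomorphic in $\C\setminus(-\infty,0]$.
\end{proof}

\end{document}
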